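# Full ∗-homomorphisms into 𝒵-stable C∗-algebras: classification without projections or simplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gabe and Miller proved that their total stable invariant $\underline KT_s$ classifies embeddings $A\to B$ of suitable stable nuclear C∗-algebras, provided that $A$ contains a full projection and $B$ is simple. We remove both hypotheses and require only that $B$ be exact rather than nuclear. The codomain may be stably projectionless, and it may have both tracial and purely infinite quotients.

## 1. Introduction

A ∗-homomorphism $\phi\colon A\to B$ is *full* if $\phi(a)$ generates $B$ as a closed ideal for every $a\ne0$. For simple $B$ this just means that $\phi$ is injective. A morphism $\underline KT_s(A)\to\underline KT_s(B)$ of the total stable invariant [GM, Definition 8.1] is *faithful* if it takes every non-zero positive trace on $B$ to a faithful trace on $A$. Approximate unitary equivalence is taken with multiplier unitaries. The algebras $A$ and $B$ are always non-zero.

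### Previously known results

Let $A$ be separable and nuclear, and suppose that it satisfies the UCT.

* The Kirchberg–Phillips theorem classifies embeddings of $A$ into purely infinite simple algebras. More generally, full $\mathcal O_\infty$-stable maps are classified; see [Ga2] and also [BG].
* Carrión, Gabe, Schafhauser, Tikuisis and White classify unital embeddings into **unital simple** separable nuclear $\mathcal Z$-stable algebras [CGSTW, Theorem B]. For simple $A$ this is also due to Gong, Lin and Niu [GLN].
* Gabe and Miller [GM, Theorem C] classify embeddings $A\to B$ by $\underline KT_s$ when $A$ is stable **with a full projection** and $B$ is stable, **simple**, separable, nuclear and $\mathcal Z$-stable. This excludes every embedding into a stably projectionless algebra.

Gong and Lin [GL] proved the isomorphism theorem for stably projectionless algebras. The papers [Sc, HW, ELN] go in other directions: exact domains, or certain unital codomains that need not be $\mathcal Z$-stable.

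### New results

**Theorem 1.** *Let $A$ be a separable nuclear C∗-algebra satisfying the UCT. Let $B$ be a separable, exact, stable, $\mathcal Z$-stable C∗-algebra with compact primitive ideal space. Then $\phi\mapsto\underline KT_s(\phi)$ is a bijection from the approximate unitary equivalence classes of full ∗-homomorphisms $A\to B$ onto the faithful morphisms $\underline KT_s(A)\to\underline KT_s(B)$.*

Compactness is meant without any Hausdorff assumption, and it is necessary for a full map to exist. Indeed, if $\phi((a-\varepsilon)_+)$ is full, then $\operatorname{Prim}B$ equals the compact set $\{P:\|\phi(a)+P\|\ge\varepsilon\}$.

**Corollary 2.** *Theorem C of [GM] holds without assuming that $A$ is stable or contains a projection, and with $B$ exact instead of nuclear.*

**Corollary 3.** *For every stable simple separable nuclear $\mathcal Z$-stable C∗-algebra $A$ satisfying the UCT,*
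$$\operatorname{Aut}(A)/\overline{\operatorname{Inn}(A)}\cong\operatorname{Aut}(\underline KT_s(A)).$$

This removes the projection hypothesis from [GM, Corollary E].

**Corollary 4.** *Let $A$ be as in Theorem 1 and unital, and let $B$ be any unital separable exact $\mathcal Z$-stable C∗-algebra. Up to approximate unitary equivalence, unital full ∗-homomorphisms $A\to B$ correspond bijectively to faithful morphisms of $\underline KT_s$ preserving the class of the unit.*

This removes simplicity from [CGSTW, Theorem B]. For example, it applies to
$$B=\{f\in C([0,1],\mathcal O_\infty):f(0)\in\mathbb C1\}\otimes\mathcal Z .$$

A sequel to [CGSTW], covering non-unital classification, has been announced in [CGSTW] and [GM]. I know of no public version. It should be expected to overlap with Corollaries 2 and 3. Those announcements do not mention codomains with both tracial and purely infinite quotients. Non-nuclear domains are not treated here.

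### Method

We follow the trace-kernel strategy of [Sc, CGSTW], including the idea of identifying $K_1$ of the trace-kernel ideal with an algebraic $K_1$-group. That strategy shows that the maps being classified are themselves absorbing. This uses separable stability of the trace-kernel ideal, which fails for a unital codomain with a purely infinite quotient.

We instead add an absorbing representation and remove it afterwards (Section 6). The removal takes place in relative commutants, and it treats the finite and infinite parts of $B$ simultaneously.

## 2. Quoted results

### 2.1 The invariant

Write $C^\dagger$ for the forced unitisation of $C$, $T_1(C)$ for its tracial states, and $T_+(C)$ for the positive traces on the Pedersen ideal $\operatorname{Ped}(C)$. We identify the latter with the densely finite lower semicontinuous traces. Elements with a local unit lie in $\operatorname{Ped}(C)$. A ∗-homomorphism maps Pedersen ideal into Pedersen ideal, and onto it if it is surjective.

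Put $V(C)=T_{\mathbb R}(C)^*$. By [GM2], this is the space of functions $\hat a\colon\tau\mapsto\tau(a)$ on $T_+(C)$, for $a\in\operatorname{Ped}(C)_{sa}$. Write $\underline K$ for total K-theory, and $\operatorname{Hom}_\Lambda$ for homomorphisms commuting with the Bockstein maps. The following facts from [GM, §§4–8] hold for all C∗-algebras.

**(I1)** The group $K_1^\Delta(C)$ is an abelian quotient of the group of unitaries in $1+M_\infty(\operatorname{Ped}(C))$. There is a natural exact sequence
$$K_0(C)\xrightarrow{\rho}V(C)\xrightarrow{\mathrm{Th}}K_1^\Delta(C)\xrightarrow{o}K_1(C)\to0,$$
with $\mathrm{Th}(\hat a)=[e^{2\pi ia}]_\Delta$ and $o[u]_\Delta=[u]_1$. The Hausdorffisation is $\overline K{}_1^\Delta(C)=K_1^\Delta(C)/\mathrm{Th}(\overline{\operatorname{im}\rho})$.

**(I2)** There are natural maps $\zeta_n\colon K_0(C;\mathbb Z/n)\to K_1^\Delta(C)$ such that $o\zeta_n$ is the Bockstein map $\nu_n\colon K_0(C;\mathbb Z/n)\to K_1(C)$.

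The invariant $\underline KT_s(C)$ consists of $\underline K(C)$, $\overline K{}_1^\Delta(C)$ and $V(C)$, with the maps $\rho,\mathrm{Th},o,\zeta_n$. A morphism is a triple $(\alpha,\beta,\gamma)$ commuting with these and the Bockstein maps, with $\gamma$ linear, positive and continuous. It is faithful when
$$\gamma(\hat a)(\tau)>0\qquad(0\ne a\in\operatorname{Ped}(A)_+,\ 0\neq\tau\in T_+(B)).$$

Let $\operatorname{Inv}(C)$ be the same data with $K_1^\Delta$ in place of $\overline K{}_1^\Delta$, regarded just as a diagram of abelian groups. Morphisms of such diagrams can be subtracted.

**(I3)** Full hereditary inclusions induce isomorphisms of both invariants, and multiplier unitaries act trivially on both. Approximately unitarily equivalent maps agree on $\underline KT_s$.

**(I4)** Call $C$ *tracially unital* if all of $T_+(C)$ consists of bounded traces and $T_1(C)$ is compact. In that case $V(C)\cong\operatorname{Aff}T_1(C)$, with the uniform topology.

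### 2.2 Consequences of 𝒵-stability

Write $\precsim$ for Cuntz subequivalence and $d_\tau(x)=\lim_k\tau((x^*x)^{1/k})$.

**(Z1)** Let $C$ be exact and $\mathcal Z$-stable, and let $x,y\in(C\otimes\mathcal K)_+$ with $y$ full. If $d_\tau(x)<d_\tau(y)$ for all non-zero $\tau\in T_+(C)$, then $x\precsim y$.

This combines almost unperforation [Rø, Theorem 4.5], its description by functionals [ERS, Proposition 6.2], and the fact that quasitraces on exact algebras are traces ([Ha], [BK, Remark 2.29]). It includes the case $T_+(C)=\{0\}$.

**(Z2)** In a unital $\mathcal Z$-stable C∗-algebra, full projections with the same $K_0$-class are Murray–von Neumann equivalent [Ji].

### 2.3 Tracial sequence algebras

Write $C_\infty=\ell^\infty(C)/c_0(C)$. Suppose that $C$ is separable and $\mathcal Z$-stable, with $T_1(C)$ compact and non-empty. Let $C^\infty$ be the quotient of $C_\infty$ by the sequences with $\sup_{\tau\in T_1(C)}\tau(x_n^*x_n)\to0$. A *limit trace* has the form $(x_n)\mapsto\lim_{\mathcal U}\tau_n(x_n)$, where $\tau_n\in T_1(C)$ and $\mathcal U$ is a free ultrafilter.

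**(T1)** $C^\infty$ is unital, and all its unitaries are exponentials.

**(T2)** The convex hull of the limit traces is dense in $T_1(C^\infty)$.

**(T3)** Two ∗-homomorphisms from a separable nuclear algebra into $C^\infty$ that agree on all traces are unitarily equivalent.

**(T4)** If $F$ is unital, separable and nuclear, every continuous affine map $T_1(C^\infty)\to T_1(F)$ is induced by a ∗-homomorphism $F\to C^\infty$.

These are [CETW, Propositions 2.1 and 2.5, Theorems 2.2 and 2.6]. They are stated there for algebras with complemented partitions of unity. That hypothesis holds by [CETWW, Proposition 2.3] and [TC, Theorem 1.4]. For nuclear $C$ it is [CETWW, Theorem I].

### 2.4 KK-theory

From now on $A$ is as in Theorem 1.

Suppose $\phi,\psi\colon A\to C$ agree modulo an ideal $I$. They define a map $(\phi,\psi)$ into the pullback $C\oplus_{C/I}C$, which is a split extension of $C$ by $I$. Put
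$$[\phi,\psi]=\underline K((\phi,\psi))-\underline K((\psi,\psi))\in\operatorname{Hom}_\Lambda(\underline K(A),\underline K(I)).$$
This is the action on $\underline K$ of the KK-class of the Cuntz pair. It is natural, homotopy invariant, and additive under orthogonal sums. On $K_1$ it sends $[u]_1$ to $[\phi(u)\psi(u)^*]_1$.

Let $H=\ell^2(\mathbb N)$, $\mathbb B=\mathcal B(H)$ and $\tilde H=\mathbb C\oplus H$, with the extra coordinate indexed by $0$. Fix $\sigma_0\colon A\to\mathbb B$, the infinite repeat of the direct sum of a faithful representation and the zero representation on $\mathbb C$. Put
$$R(C)=C\otimes\mathcal K(\tilde H)+1\otimes\mathcal B(\tilde H)\subseteq C^\dagger\otimes\mathcal B(\tilde H).$$
For $x\in C$ and $b\in\mathbb B$, write $x\oplus b=x\otimes e_{00}+1\otimes(0\oplus b)\in R(C)$.

Let $I$ be an ideal in a separable C∗-algebra $C$, and put $I_s=I\otimes\mathcal K(\tilde H)$.

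**(K1)** Let $\pi\colon C\to A$ be a surjection with kernel $I$ such that $K_0(\pi)$ and $K_1(\pi)$ have right inverses. Then there is a ∗-homomorphism $\Psi\colon A\to R(C)$ with $\Psi(\pi(x))\equiv x\oplus\sigma_0(\pi(x))$ modulo $I_s$ for all $x\in C$.

**(K2)** Given $\psi\colon A\to C$ and $\lambda\in\operatorname{Hom}_\Lambda(\underline K(A),\underline K(I))$, there is a ∗-homomorphism $\Psi\colon A\to R(C)$ with $\Psi\equiv\psi\oplus\sigma_0$ modulo $I_s$ and $[\Psi,\psi\oplus\sigma_0]=\lambda$.

**(K3)** If $\phi,\psi\colon A\to C$ agree modulo $I$ and $[\phi,\psi]=0$, there are unitaries $u_n\in1+I_s$ with $u_n(\phi\oplus\sigma_0)u_n^*\to\psi\oplus\sigma_0$ pointwise in norm.

These are standard with $\mathcal M(I_s)$ in place of $R(C)$. The representation $1\otimes\sigma_0$ is absorbing by [Ka, Theorem 6]. In (K1), the UCT [RS] shows that the extension has zero Ext-class, so its sum with an absorbing trivial extension splits. Statement (K2) combines the universal multicoefficient theorem [DL] with KK-existence [CGSTW, Theorem 5.14]. Statement (K3) is the stable uniqueness theorem of Lin and Dadarlat–Eilers, in the form of [Da, §3 and Theorem 4.1].

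All three transfer to $R(C)$, because $R(C)$ is the pullback of $\mathcal M(I_s)$ and $R(C)/I_s$ over $\mathcal M(I_s)/I_s$.

We will apply them inside non-separable algebras. Since $\underline K(A)$ is countable and $\underline K$ is continuous, a homomorphism from $\underline K(A)$ to the total K-theory of any algebra factors through that of a separable subalgebra. If such a homomorphism vanishes in the large algebra, it vanishes in some larger separable subalgebra. The same holds for $K_*$.

## 3. An extension associated with $B$

From now on $B$ is as in Theorem 1.

**Lemma 3.1.** *$B\cong B_0\otimes\mathcal K$ for some tracially unital $\mathcal Z$-stable algebra $B_0$.*

*Proof.* Compactness of $\operatorname{Prim}B$ gives a full positive contraction $e\in\operatorname{Ped}(B)$. Choose a positive contraction $z\in\mathcal Z$ whose spectral distribution is Lebesgue measure on $[0,1]$ [Rø, Theorem 2.1]. Put
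$$b=(e\otimes1-1\otimes z)_+\in C^*(e)\otimes\mathcal Z\subseteq\operatorname{Ped}(B\otimes\mathcal Z).$$
The ideal generated by $b$ contains $(e-\varepsilon)_+\otimes(\varepsilon-z)_+$ for every $\varepsilon>0$, so $b$ is full. Let $B_0$ be the hereditary subalgebra generated by $b$. It is $\mathcal Z$-stable [TW, Corollary 3.1], and $B_0\otimes\mathcal K\cong B$ by Brown's stable isomorphism theorem.

Every trace in $T_+(B_0)$ is the restriction of some $\tau\in T_+(B\otimes\mathcal Z)$. On $C^*(e)\otimes\mathcal Z$ the trace $\tau$ is a product trace, so
$$\|\tau|_{B_0}\|=d_\tau(b)=\tau(e\otimes1)<\infty .$$
By (I3), $\widehat{e\otimes1}=\hat x$ for some $x\in\operatorname{Ped}(B_0)_{sa}$. Hence $T_1(B_0)$ is the set of positive traces of norm at most one with $\tau(x)=1$. This set is compact. ∎

Write $B_0=B_1\otimes\mathcal Z$ and $B=B_1\otimes\mathcal Z\otimes\mathcal K(H)$. Regard $M_k(B_0)$ as the top-left corner of $B$. Put $T=T_1(B_0)$, and extend its elements to $B$. They form a base of $T_+(B)$. For $x\in B$ put
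$$\operatorname{rk}x=\sup_{\tau\in T}d_\tau(x),$$
with $\operatorname{rk}=0$ if $T$ is empty. Rank is subadditive, is invariant under adjoints, and does not increase under multiplication by multipliers.

Let $N=B+1\otimes\mathcal Z\otimes\mathbb B\subseteq\mathcal M(B)$. This is a unital $\mathcal Z$-stable algebra containing $\mathbb B$. Isometries in $\mathbb B$ let us form direct sums inside $N$ and identify $M_k(N)$ with $N$. We use two ideals of $N_\infty$:

* $E$ is the closed ideal generated by the constant sequences from $B$;
* $J$ consists of the classes of bounded sequences $(x_n)$ in $B$ with $\operatorname{rk}x_n\to0$.

For $x\in N$ put $|x|_0=\inf_{y\in B}(\|x-y\|+\operatorname{rk}y)$. An element $x=(x_n)$ belongs to $J$ exactly when $|x_n|_0\to0$. Moreover $\limsup_n|x_n|_0\le\operatorname{dist}(x,J)$. Thus $J$ is closed.

It also follows that Kirchberg's ε-test [CETW, Lemma 1.1] applies to membership in $J$. Explicitly, consider countably many conditions "$P(x)=0$" or "$P(x)\in J$", where each $P$ is a ∗-polynomial with coefficients in $N_\infty$. Let $x$ range over a fixed ball, the positive contractions, or the unitaries. If any finitely many conditions can be satisfied up to arbitrarily small norm error, then all can be satisfied exactly.

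**Lemma 3.2.**

1. *Every separable subset of $N_\infty$ commutes with a unital copy of $\mathcal Z$.*
2. *For separable subsets $I\subseteq J$ and $S\subseteq N_\infty$, some positive contraction in $J$ commutes with $S$ and acts as a unit on $I$.*
3. *For separable $S\subseteq B_\infty$ there are isometries $s,t\in N_\infty$ with $ss^*+tt^*=1$ and $sx=x$ for all $x\in S$.*
4. *If $b\in\mathbb B_+$ is not compact and $x\in B_\infty$, then $t^*(b+x)t=1$ for some $t\in N_\infty$.*

*Proof.* For (1), use $\mathcal Z\cong\mathcal Z^{\otimes\infty}$ and a diagonal argument. For (2), use a quasicentral approximate unit and the ε-test.

For (3), take isometries $s_n\in\mathbb B$ with infinite-dimensional cokernel that fix the first $k_n$ basis vectors, where $k_n$ grows sufficiently fast. Let $t_n$ be complementary isometries.

For (4), choose isometries $s_j\in\mathbb B$ with orthogonal ranges inside a spectral subspace on which $b$ is bounded below. The bounded sequence $t_j=b^{-1/2}s_j$ satisfies $t_j^*bt_j=1$ and $\|yt_j\|\to0$ for all $y\in B$. A sufficiently fast subsequence defines $t$. ∎

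Call a positive element of $N_\infty$, or a positive matrix over $N_\infty$, *large* if its entries generate a closed ideal containing $B$. A map into $E$ is full exactly when it takes non-zero positive elements to large ones.

Suppose that $x$ is large and commutes with a unital copy of $\mathcal Z$. Since $\mathcal Z$ is simple, $zx$ is then large for every non-zero $z\in\mathcal Z_+$.

By compactness, fix $c_1\in(B_1)_+$ with $(c_1-1)_+$ full. Put $c=c_1\otimes1\in B_0$. Since $T$ is compact, there is $\eta>0$ with $d_\tau((c-1)_+)\ge\eta$ for all $\tau\in T$.

**Lemma 3.3.**

1. *If $x\in N_\infty$ is large and $f\in J_+$, then $f=s^*xs$ for some $s\in N_\infty$. In particular, $J\subseteq E$.*
2. *$M_k(B_0)_\infty\subseteq E$ for every $k$.*
3. *If $x=(x_n)\in M_k(B_0)_\infty$ is positive and $\liminf_n\inf_{\tau\in T}\tau(x_n)>0$, then its image in $E/J$ is full.*

*Proof.* We first record an observation about bounded positive sequences in $N$ and a fixed $\delta>0$:
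$$f_n\precsim(x_n-\delta)_+\text{ for large }n\quad\Longrightarrow\quad f=s^*xs\text{ for some }s\in N_\infty.\tag{3.1}$$
Indeed, choose $t_n$ with $\|t_n^*(x_n-\delta)_+t_n-f_n\|\to0$. Put $s_n=\chi(x_n)t_n$, where $\chi(u)=((u-\delta)_+/u)^{1/2}$. Then $s_n^*x_ns_n=t_n^*(x_n-\delta)_+t_n$. The sequence $(s_n)$ is bounded because $\chi(u)^2\le\delta^{-1}(u-\delta)_+$.

(1) Choose $\delta>0$ and $r_1,\dots,r_m\in B_\infty$ with $\|c-\sum_ir_i^*(x-\delta)_+r_i\|<1$. Put
$$y_n=(x_n-\delta)_+^{1/2}\Big(\sum_ir_{i,n}r_{i,n}^*\Big)(x_n-\delta)_+^{1/2}\in B.$$
For large $n$ we have $(c-1)_+\precsim y_n^{\oplus m}$. So $y_n$ is full and $d_\tau(y_n)\ge\eta/m$ on $T$. Represent $f$ by positive elements $f_n$ with $\operatorname{rk}f_n\to0$. By (Z1), eventually $f_n\precsim y_n\precsim(x_n-\delta)_+$. Apply (3.1). Taking $x=c$ gives $J\subseteq E$.

(2) Elements of $M_k(B_0)_+$ have rank at most $k$. By (Z1) they are Cuntz below $(c^{\oplus m}-1)_+$ whenever $m\eta>k$. Apply (3.1).

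(3) Choose norm-one $z_n\in\mathcal Z_+$ whose ranks tend to zero, and put $w_n=c_1\otimes z_n$. Then $w=(w_n)\in J$, and each $(w_n-\frac12)_+$ is full.

For some $\delta\in(0,\frac12)$ we have $d_\tau((x_n-\delta)_+)\ge\delta$ for all $\tau\in T$ and all large $n$. If $m\delta>1$, then (Z1) gives
$$c\precsim\big((x_n\oplus w_n)^{\oplus m}-\delta\big)_+ .$$
By (3.1), $c$ lies in the ideal generated by $x$ and $w$. ∎

We now have an extension and an inclusion
$$0\to J\xrightarrow{j}E\xrightarrow{q}D\to0,\qquad\iota\colon B\to E.$$
If $T=\emptyset$, then $D=0$. In that case the assertions below about $D$ are trivial, and the zero map into $D$ counts as full.

Otherwise, put $D_k=q(M_k(B_0)_\infty)$. For $x\in M_k(B_0)$ and $\tau\in T$,
$$\varepsilon^2d_\tau((|x|-\varepsilon)_+)\le\tau(x^*x)\le\|x\|^2d_\tau(x).$$
These inequalities identify $D_k$ with $M_k(B_0)^\infty$. Thus $D_k=M_k(D_1)$ is a full unital corner of $D$ to which (T1)–(T4) apply. In particular $V(D)=\operatorname{Aff}T_1(D_1)$, and
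$$K_1(D)=0,\qquad\rho_D\colon K_0(D)\to V(D)\text{ is bijective}.\tag{3.2}$$
Here $K_1(D)=0$ follows from (T1). Injectivity of $\rho_D$ is (T3) for the domain $\mathbb C$. Surjectivity follows from (T4) for $F=\mathbb C^2$, after adding an integer to a given affine function so that it takes values in some $[0,k]$.

## 4. Maps into the quotient

**Lemma 4.1.** *Let $C\subseteq D$ be a separable C∗-subalgebra, and let $v\in D$ be a contraction such that $v^*v$ acts as a unit on $C$. There is a unitary $u\in N_\infty$ with $ux=vx$ in $D$ for all $x\in C$.*

*Proof.* Lift $v$ to a contraction in $E$, again written $v$. Choose $s,t$ as in Lemma 3.2(3), with $s$ fixing $v$ and a separable set of lifts of $C$. Put
$$u=\begin{pmatrix}s&t\end{pmatrix}\begin{pmatrix}v&(1-vv^*)^{1/2}\\(1-v^*v)^{1/2}&-v^*\end{pmatrix}\begin{pmatrix}s^*\\t^*\end{pmatrix}.$$
For each of the chosen lifts $x$, we have $ux=vx+t(1-v^*v)^{1/2}x\equiv vx$ modulo $J$. ∎

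**Proposition 4.2.**

1. *If $\theta,\theta'\colon A\to D$ satisfy $V(\theta)=V(\theta')$, they are conjugate by a unitary in $N_\infty$.*
2. *Let $\gamma\colon V(A)\to V(B)$ be part of a faithful morphism. There is a full ∗-homomorphism $\theta\colon A\to D$ with $V(\theta)=V(q\iota)\gamma$.*

*Proof.* Let $g\in A$ be strictly positive, and let $A_n$ be the hereditary subalgebra generated by $(g-1/n)_+$. These nuclear algebras increase and have dense union. Each $A_n$ has a positive contractive local unit $e_n\in A_{n+1}$, so $A_n\subseteq\operatorname{Ped}(A)$.

Every element of $V(A)$ has the form $\hat a$ with $a\in(A_n)_{sa}$ for some $n$. To see this, note that the algebraic ideal generated by $\bigcup A_n$ is dense and so contains $\operatorname{Ped}(A)$. For $a\in A_n$ and $x,y\in A$, we have $\tau(xay)=\tau(ayxe_n)$ for all traces $\tau$, and $ayxe_n\in A_{n+1}$. Now take real parts.

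Call a ∗-homomorphism $\vartheta\colon A_n\to D$ *bounded* if some positive contraction $d\in D$ acts as a unit on its image. Since $p=1_{D_1}$ is full, we can then write $(2d-1)_+=\sum_{i=1}^kr_i^*pr_i$. The element $v=\sum_ie_{i1}pr_i$ satisfies $v^*v=(2d-1)_+$. By Lemma 4.1, $\vartheta$ is conjugate to a map into $D_k$.

By (T3) and Lemma 4.1 again, two bounded maps $A_n\to D$ that agree on traces are therefore conjugate by a unitary in $N_\infty$.

(1) The restrictions of $\theta$ and $\theta'$ to $A_n$ are bounded, hence conjugate. The ε-test gives a single unitary that works on all of $A$.

(2) For $\tau\in T_1(D_1)$, define a positive trace $\tau_A$ on $\operatorname{Ped}(A)$ by
$$\tau_A(a)=\big(V(q\iota)\gamma(\hat a)\big)(\tau),\qquad a=a^*.$$
Fix $n$ and choose $k>\sup_\tau\tau_A(e_n)$. Then $k^{-1}\tau_A|_{A_n}$ extends to a tracial state on $A_n^\dagger$, which depends continuously and affinely on $\tau$. By (T4) there is $\theta_n\colon A_n\to D_k$ with
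$$\widehat{\theta_n(a)}=V(q\iota)\gamma(\hat a),\qquad a\in(A_n)_{sa}.$$
For non-zero $a\in(A_n)_+$, the value of this function at every limit trace is at least $\min_T\gamma(\hat a)>0$. So $\theta_n(a)$ is full by Lemma 3.3(3).

Conjugating inductively, arrange that $\theta_{n+1}|_{A_n}=\theta_n$. These maps extend to $\theta\colon A\to D$, and $V(\theta)=V(q\iota)\gamma$. Every non-zero closed ideal of $A$ meets some $A_n$ non-trivially, so $\theta$ is full. ∎

## 5. The K-theory of the extension

**Lemma 5.1.**

1. *$V(j)=0$, and $V(q)$ is bijective.*
2. *The map $j_*$ identifies $K_0(J)$ with $\ker\rho_E$. It is bijective on every $K_i(\,\cdot\,;\mathbb Z/n)$.*
3. *The formula $\omega[u]_1=[u]_\Delta$ defines an isomorphism $\omega\colon K_1(J)\to K_1^\Delta(E)$. It satisfies $o_E\omega=j_*$ and $\omega\nu_n=\zeta_nj_*$.*

*Proof.* (1) By Lemma 3.2(2), $J=\operatorname{Ped}(J)\subseteq\operatorname{Ped}(E)$. Put $x=(c-1)_+$, and choose a positive contraction $g\in\operatorname{Ped}(B)$ with $gx=x$.

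Let $f\in J$ be a positive contraction and let $m\ge1$. By Lemma 3.3(1), $f^{\oplus m}=r^*r$ for some $r=x^{1/2}s$. Then $rr^*\le g$, so $m\tau(f)\le\tau(g)$ for all $\tau\in T_+(E)$. As $m$ is arbitrary, these traces vanish on $J$. Since $q(\operatorname{Ped}(E))=\operatorname{Ped}(D)$, composition with $q$ identifies $T_+(D)$ with $T_+(E)$. This proves (1).

(2) By (3.2), $K_1(D)=0$ and $K_0(D)$ is uniquely divisible. Hence $K_*(D;\mathbb Z/n)=0$. Also $\ker K_0(q)=\ker\rho_E$, by (1) and (3.2). Now apply the six-term exact sequences.

(3) Since $V(j)=0$, the map $K_1^\Delta(j)$ kills $\operatorname{im}\mathrm{Th}_J$. It therefore factors as $\omega o_J$. The two identities follow from naturality and (I2).

Let $p\in D$ be a projection with a self-adjoint lift $h\in\operatorname{Ped}(E)$. With the appropriate sign convention, the exponential map is $\partial[p]_0=[e^{2\pi ih}]_1$. So $\omega\partial[p]_0=\mathrm{Th}_E(\hat h)$. Such classes generate $K_0(D)$, and we obtain a commutative diagram with exact rows:
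$$\begin{array}{ccccccccc}
K_0(E)&\to&K_0(D)&\xrightarrow{\partial}&K_1(J)&\to&K_1(E)&\to&0\\
\|&&\downarrow&&\downarrow{\scriptstyle\omega}&&\|\\
K_0(E)&\to&V(E)&\to&K_1^\Delta(E)&\to&K_1(E)&\to&0.
\end{array}$$
The second vertical arrow is the isomorphism $V(q)^{-1}\rho_D$. The five lemma finishes the proof. ∎

For $\lambda\in\operatorname{Hom}_\Lambda(\underline K(A),\underline K(J))$ with $K_1$-component $\lambda_1$, define the triple
$$\lambda^\sharp=(j_*\lambda,\ \omega\lambda_1o_A,\ 0).$$

**Lemma 5.2.** *The assignment $\lambda\mapsto\lambda^\sharp$ is injective. Every morphism $(\alpha,\beta,0)\colon\operatorname{Inv}(A)\to\operatorname{Inv}(E)$ is of the form $\lambda^\sharp$. If $\phi,\psi\colon A\to E$ satisfy $q\phi=q\psi$, then*
$$\operatorname{Inv}(\phi)-\operatorname{Inv}(\psi)=[\phi,\psi]^\sharp.$$

*Proof.* Injectivity follows from Lemma 5.1 and surjectivity of $o_A$.

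Let $(\alpha,\beta,0)$ be a morphism. Then $\rho_E\alpha_0=0$. By Lemma 5.1(2), the equation $j_*\lambda=\alpha$ defines all components of $\lambda$ except $\lambda_1$.

Also $\beta\,\mathrm{Th}_A=0$, so $\beta=\omega\lambda_1o_A$ for a unique $\lambda_1$. Applying $o_E$ gives $j_*\lambda_1=\alpha_1$.

The map $j_*$ is injective on every component except possibly $K_1$. Hence $\lambda$ commutes with every Bockstein map whose target is not $K_1$. For the remaining ones,
$$\omega\nu_n\lambda=\zeta_nj_*\lambda=\zeta_n\alpha=\beta\zeta_n=\omega\lambda_1\nu_n,$$
and $\omega$ is injective.

In the last formula, the $\underline K$-component is immediate from the definition of $[\phi,\psi]$. The $V$-component follows from injectivity of $V(q)$. The remaining component is $[\phi(u)]_\Delta-[\psi(u)]_\Delta=\omega[\phi(u)\psi(u)^*]_1$. ∎

The next lemma explains why the Hausdorffised group is the right invariant.

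**Lemma 5.3.** *The inclusion $\iota$ is injective on $\underline K$ and on $V$. Its kernel on $K_1^\Delta$ is $\mathrm{Th}_B(\overline{\operatorname{im}\rho_B})$. Thus it induces a componentwise injective morphism of diagrams $\underline KT_s(B)\to\operatorname{Inv}(E)$.*

*Proof.* For every C∗-algebra $C$, the map $K_*(C)\to K_*(C_\infty)$ is injective, by lifting partial isometries and products of exponentials. Applying this also to the tensor products of $B$ with dimension-drop algebras gives injectivity on $\underline K$. Each $\tau\in T$ is the restriction of a limit trace, which gives injectivity on $V$.

By (I1), it remains to show that for $f\in V(B)=\operatorname{Aff}T$,
$$V(\iota)f\in\operatorname{im}\rho_E\iff f\in\overline{\operatorname{im}\rho_B}.\tag{5.1}$$
We may assume $T\neq\emptyset$. The algebra $(B_0)_\infty$ is full and hereditary in $E$. So each element of $K_0(E)$ has the form $[(p_n)]-[1_m]$, where $k$ and $m$ are fixed and $p_n\in M_k(B_0^\dagger)$ are projections with $p_n-1_m\in M_k(B_0)$.

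By Lemma 5.1(1) and (T2), limit traces separate the elements of $V(E)$. Consequently
$$\rho_E([(p_n)]-[1_m])=V(\iota)f\iff\rho_B([p_n]-[1_m])\to f\text{ uniformly on }T.$$
This proves the forward implication in (5.1). For the converse it suffices to prove the following uniform bound.

*Claim.* If $x\in K_0(B_0)$ and $\|\rho(x)\|<m$, then $x=[p]-[1_m]$ for a projection $p\in M_{2m}(B_0^\dagger)$ with $p-1_m\in M_{2m}(B_0)$.

Put $C=B_1^\dagger\otimes\mathcal Z$, a split extension of $\mathcal Z$ by $B_0$. Every tracial state of $C$ takes a value in $(-m,m)$ on $x$. In $K_0(C)$, write $x=[p']-[1_l]$ with $p'$ full and $l>m$.

By (Z1), $1_{l-m}\precsim p'$. A complementary projection $p''$ has class $x+[1_m]$. By (Z1) again, $p''$ is equivalent to a projection $p\in M_{2m}(C)$.

The image of $p$ in $M_{2m}(\mathcal Z)$ has class $[1_m]$. It is unitarily equivalent to $1_m$, since $\mathcal Z$ has stable rank one. Lift this unitary by the splitting and conjugate $p$ by it. Then $p-1_m\in M_{2m}(B_0)$. As $K_0(B_0)\to K_0(C)$ is injective, the claim follows. ∎

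For a morphism $\Phi\colon\underline KT_s(A)\to\underline KT_s(B)$, let $\Phi^E$ be the composite
$$\operatorname{Inv}(A)\to\underline KT_s(A)\xrightarrow{\Phi}\underline KT_s(B)\to\operatorname{Inv}(E).$$
By Lemma 5.3, $\Phi^E$ determines $\Phi$. For $\phi\colon A\to B$ we have $\underline KT_s(\phi)^E=\operatorname{Inv}(\iota\phi)$.

## 6. Removing an absorbing summand

First we move the absorbing representation into $N_\infty$. Choose isometries $s_1,s_2,\ldots\in\mathbb B$ with $\sum s_is_i^*=1$ strongly. Put $S_0=(1,0)^T$ and $S_i=(0,s_i)^T$ for $i\ge1$. The formulas
$$\Theta(x\otimes e_{il})=S_ixS_l^*,\qquad\Theta(1\otimes b)=\sum_{i,l}b_{il}S_iS_l^*\in M_2(\mathbb B)$$
define a unital ∗-homomorphism $\Theta\colon R(E)\to M_2(N_\infty)$. The second formula is a spatial amplification of $b\in\mathcal B(\tilde H)$. It is compatible with the first because $\Theta(1\otimes b)S_l=\sum_ib_{il}S_i$ converges in norm.

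The map $\Theta$ takes $J\otimes\mathcal K(\tilde H)$ into $M_2(J)$ and respects the top-left corners. Moreover,
$$\Theta(x\oplus\sigma_0(a))=\operatorname{diag}(x,\sigma(a)),$$
where $\sigma\colon A\to\mathbb B$ is an amplification of $\sigma_0$. In particular, $\sigma(a)$ is non-compact for $a\ne0$. In this section $\oplus$ denotes diagonal matrices.

The following lemma uses the excision technique of Kirchberg, familiar also from the work of Elliott–Kucerovsky and Matui–Sato.

**Lemma 6.1.** *Let $\pi\colon A^\dagger\to M_m(N_\infty)$ and $\pi'\colon A^\dagger\to M_n(N_\infty)$ be unital ∗-homomorphisms. Let $g,h\in M_m(N_\infty)_+$ satisfy $gh=0$. Suppose that $h$ commutes with $\pi$, and that $h\pi(a)$ is large for every non-zero $a\in A^\dagger_+$.*

*For every positive $x\in M_n(J)$ commuting with $\pi'$, there is $y\in M_{m,n}(J)$ such that*
$$y^*y=x,\qquad gy=0,\qquad\pi(a)y=y\pi'(a)\quad(a\in A^\dagger).$$

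*Proof.* Using isometries in $\mathbb B$, we may assume $m=n=1$. The map $\kappa(a)=\pi'(a)x$ is completely positive with values in $J$.

It suffices to find $y$ with $gy=0$ and $y^*\pi(a)y=\kappa(a)$ for all $a\in A^\dagger$. Indeed, then $y^*y=x$, so $y\in J$. Expanding the square gives $|\pi(a)y-y\pi'(a)|^2=0$.

By the ε-test, it is enough to approximate $\kappa$ on a finite set $\mathcal F\ni1$ by maps $y^*\pi(\cdot)y$ with $y\in h^{1/2}N_\infty$. Including $1$ in $\mathcal F$ bounds $\|y\|$.

The map $\kappa$ is a point-norm limit of finite sums of maps of the form
$$a\mapsto\sum_{i,l}\mu(d_i^*ad_l)\,b_i^*b_l,\tag{6.1}$$
where $\mu$ is a pure state of $A^\dagger$, $d_i\in A^\dagger$ and $b_i\in J$. To see this, use nuclearity to factor $\kappa$ approximately through some $M_k$. A completely positive map $M_k\to J$ is a sum of maps $(t_{il})\mapsto\sum t_{il}b_i^*b_l$, by taking the square root of its Choi matrix. A completely positive map $A^\dagger\to M_k$ corresponds to a positive functional on $M_k(A^\dagger)$. By Krein–Milman and Kadison transitivity, it is a limit of sums of maps $a\mapsto(\mu(d_i^*ad_l))_{i,l}$.

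Choose a unital copy of $\mathcal Z$ commuting with $\pi$ and $h$. We show that a single map (6.1) can be approximated using $y\in(zh)^{1/2}N_\infty$, for any prescribed non-zero $z\in\mathcal Z_+$. A finite sum is then handled by choosing mutually orthogonal $z$'s and adding the $y$'s, since the cross terms vanish.

By excision [AAP, Proposition 2.2], there is a norm-one $e\in A^\dagger_+$ with
$$ed_i^*ad_le\approx\mu(d_i^*ad_l)e^2\qquad(a\in\mathcal F),$$
to any desired accuracy. After a small change by functional calculus, we may assume $ee'=e'$ for some non-zero $e'\in A^\dagger_+$.

Choose a positive contraction $f\in J$ with $fb_i=b_i$ for all $i$. The element $zh\pi(e')$ is large. By Lemma 3.3(1), there is $r\in(zh\pi(e'))^{1/2}N_\infty$ with $r^*r=f$. Thus $r$ is a contraction and $\pi(e)r=r$. For $y=\sum_l\pi(d_l)rb_l$ and $a\in\mathcal F$,
$$y^*\pi(a)y=\sum_{i,l}b_i^*r^*\pi(ed_i^*ad_le)rb_l\approx\sum_{i,l}\mu(d_i^*ad_l)b_i^*b_l.\qquad∎$$

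For uniqueness we use Connes' matrix trick, which turns equivalence of maps into equivalence of projections in a relative commutant; compare [Ga1, §3].

**Proposition 6.2.** *Let $\phi,\psi\colon A\to E$ be full, with $q\phi=q\psi$ and $[\phi,\psi]=0$. Then they are conjugate by a unitary in $N_\infty$.*

*Proof.* Apply (K3) in a sufficiently large separable subalgebra of $E$, then apply $\Theta$ and the ε-test. This gives a unitary $u\in1+M_2(J)$ with
$$u(\phi\oplus\sigma)u^*=\psi\oplus\sigma.$$
Let $C$ be the commutant of $(\phi\oplus\psi\oplus\sigma)(A)$ in $M_3(N_\infty)$. Let $p_1,p_2,p_3\in C$ be the diagonal matrix units, and put $C_J=C\cap M_3(J)$.

Place $u$ in rows $2,3$ and columns $1,3$. The resulting element $w\in C$ satisfies
$$w^*w=p_1+p_3,\qquad ww^*=p_2+p_3,\qquad w\equiv e_{21}+p_3\pmod{M_3(J)}.$$

The unital extension $\phi^\dagger\colon A^\dagger\to N_\infty$ takes non-zero positive elements to large ones. On $A$ this is fullness, and outside $A$ it follows from Lemma 3.2(4).

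Apply Lemma 6.1 with $\pi=\phi^\dagger$, $\pi'=(\phi\oplus\psi\oplus\sigma)^\dagger$, $h=1$ and $g=0$. It shows that every positive element of $C_J$ is $y^*y$ for some $y\in p_1C$. So $C_J$ lies in the ideal of $C$ generated by $p_1$. Likewise, it lies in the ideal generated by $p_2$.

Put $v=p_2wp_1$. Each of $p_1-v^*v$, $p_2-vv^*$ and $w-v-p_3$ lies in $C_J$. Hence $p_1$ and $p_2$ generate the same ideal $L$ of $C$, and $w\in L+\mathbb Cp_3$.

It follows that $[p_1]=[p_2]$ in $K_0(L+\mathbb Cp_3)$. This algebra is either $L$ or a split extension of $\mathbb C$ by $L$, so the equality holds in $K_0(L)$. It therefore holds in $K_0$ of the full corner
$$C'=(p_1+p_2)C(p_1+p_2)$$
of $L$. Both $p_1$ and $p_2$ are full in $C'$.

Choose a separable unital subalgebra $C''\subseteq C'$ in which $p_1,p_2$ are full and have the same class. By (Z2), $p_1\otimes1$ and $p_2\otimes1$ are equivalent in $C''\otimes\mathcal Z$.

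By Lemma 3.2(1), there is a unital copy of $\mathcal Z$ commuting with $\phi(A)$, $\psi(A)$ and the entries of $C''$. It gives a ∗-homomorphism $C''\otimes\mathcal Z\to C'$ extending the inclusion. So $p_1$ and $p_2$ are equivalent in $C'$. An implementing partial isometry has the form $Ue_{21}$, where $U\in N_\infty$ is unitary and $U\phi U^*=\psi$. ∎

**Proposition 6.3.** *Let $\theta\colon A\to D$ be full. Let $\Psi\colon A\to M_2(N_\infty)$ be a ∗-homomorphism equal to $\theta\oplus\sigma$ modulo $M_2(J)$. Then $\theta$ has a full lift $\phi\colon A\to E$. If a lift $\psi\colon A\to E$ of $\theta$ is given, we can arrange that*
$$[\phi,\psi]=[\Psi,\psi\oplus\sigma],$$
*under the usual identification $\underline K(M_2(J))=\underline K(J)$.*

*Proof.* **Step 1: a large part of $\Psi$.** Since $A$ is separable, there are non-zero $a_1,a_2,\ldots\in A_+$ such that each non-zero closed ideal contains one of them.

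Since $\theta(a_i)$ is full, there is $w_i\in J$ such that $c-w_i$ lies in the ideal generated by $\Psi_{11}(a_i)$. By Lemma 3.2(4), choose $t_i$ with $t_i^*\Psi_{22}(a_i)t_i=1$.

By Lemma 3.2(2), there are positive contractions $e_0,e\in J$ commuting with $\sigma(A)$ such that $ee_0=e_0$ and $e_0$ acts as a unit on all the elements
$$\Psi_{12}(a),\qquad\Psi_{21}(a),\qquad\Psi_{22}(a)-\sigma(a),\qquad t_iw_i.$$
Put $h=1\oplus e_0$. Then
$$\Psi(a)(1-h)=0\oplus\sigma(a)(1-e_0)=(1-h)\Psi(a),$$
so $h$ commutes with $\Psi$.

The ideal generated by the entries of $\Psi(a_i)h$ contains $\Psi_{11}(a_i)$ and
$$t_i^*\Psi_{22}(a_i)e_0t_iw_i=w_i.$$
It therefore contains $c$. So each $h\Psi(a_i)$ is large, and hence $h\Psi(a)$ is large for every non-zero $a\in A_+$. For positive $a\in A^\dagger\setminus A$, the $(1,1)$ entry of $h\Psi^\dagger(a)$ is large by Lemma 3.2(4).

**Step 2: an exact copy of $\sigma$.** Put $v_0=(0,1)^T$ and $v_1=(0,1-e)^T$. Then
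$$\Psi(a)v_1=v_1\sigma(a),\qquad hv_1=0.$$
Choose a unital copy of $\mathcal Z$ commuting with $e_0$ and the entries of $\Psi(A)$. In it choose orthogonal non-zero positive elements $z_0,z_1$.

Apply Lemma 6.1 to $\pi=\Psi^\dagger$ and $\pi'=\sigma^\dagger$, with $z_1h$ in place of $h$, and with
$$g=v_1v_1^*+z_0,\qquad x=1-(1-e)^2.$$
We obtain $y\in M_{2,1}(J)$ with $y^*y=x$, $v_1^*y=0$, $z_0y=0$ and $\Psi(a)y=y\sigma(a)$. Thus $v=v_1+y$ satisfies
$$v^*v=1,\qquad\Psi(a)v=v\sigma(a),\qquad v\equiv v_0\pmod J,\qquad z_0hv=0.$$

**Step 3: the complement.** The projection $vv^*$ commutes with $\Psi$, so
$$\phi'(a)=(1-vv^*)\Psi(a)=\Psi(a)-v\sigma(a)v^*$$
defines a ∗-homomorphism. It lifts $\theta\oplus0$, and therefore takes values in $M_2(E)$. It is full, because $z_0h\phi'(a)=z_0h\Psi(a)$ is large for every non-zero $a\in A_+$.

If $\psi$ is given, additivity yields
$$[\Psi,\psi\oplus\sigma]=[\phi',\psi\oplus0]+[v\sigma v^*,v_0\sigma v_0^*].$$
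The last term vanishes. Indeed, for $0\le r\le\pi/2$ the isometries
$$\begin{pmatrix}v\cos r\\\sin r\end{pmatrix},\qquad\begin{pmatrix}v_0\cos r\\\sin r\end{pmatrix}$$
agree modulo $J$. They give a homotopy in $M_3(N_\infty)$ from that pair to a pair of equal maps.

Finally, take $W=(s\ \ t)$ from Lemma 3.2(3), with $s$ fixing $\Psi_{11}(A)$ and, if $\psi$ is given, $\psi(A)$. Then $\phi=W\phi'W^*$ is a full lift of $\theta$, and $W(\psi\oplus0)W^*=\psi$. Conjugation by $W$ induces the usual identification of $\underline K(M_2(J))$ with $\underline K(J)$. ∎

## 7. Proofs of the main results

**Proposition 7.1.**

1. *Full maps $\phi,\psi\colon A\to E$ with $\operatorname{Inv}(\phi)=\operatorname{Inv}(\psi)$ are conjugate by a unitary in $N_\infty$.*
2. *For every faithful $\Phi\colon\underline KT_s(A)\to\underline KT_s(B)$, there is a full $\phi\colon A\to E$ with $\operatorname{Inv}(\phi)=\Phi^E$.*

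*Proof.* (1) By Proposition 4.2(1) and (I3), we may assume $q\phi=q\psi$. Lemma 5.2 gives $[\phi,\psi]=0$, and Proposition 6.2 applies.

(2) Write $\Phi^E=(\alpha,\beta,\gamma)$. By Proposition 4.2(2), there is a full $\theta\colon A\to D$ with $V(\theta)=V(q)\gamma$. By (3.2), $\theta_*=q_*\alpha_i$ on $K_i(A)$ for $i=0,1$.

We first lift $\theta$. Let $P=\{(x,a)\in E\oplus A:q(x)=\theta(a)\}$. By the Mayer–Vietoris sequence, the map
$$K_i(P)\to\{(x,y)\in K_i(E)\oplus K_i(A):q_*x=\theta_*y\}$$
is surjective, and its kernel is a quotient of $K_{1-i}(D)$. This kernel is divisible, so the surjection splits. Composing a splitting with $y\mapsto(\alpha_iy,y)$ gives a right inverse of $K_i(P)\to K_i(A)$.

These right inverses exist already for some separable subalgebra $C\subseteq P$ mapping onto $A$. Apply (K1) to $C$, and compose with $R(C)\to R(E)$ and $\Theta$. This gives a ∗-homomorphism $A\to M_2(N_\infty)$ lifting $\theta\oplus\sigma$. By Proposition 6.3, $\theta$ has a lift $\psi\colon A\to E$.

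We now correct the invariant. Since $V(q)$ is injective, $V(\psi)=\gamma$. By Lemma 5.2,
$$\Phi^E-\operatorname{Inv}(\psi)=\lambda^\sharp$$
for some $\lambda\in\operatorname{Hom}_\Lambda(\underline K(A),\underline K(J))$.

Apply (K2) in a sufficiently large separable subalgebra of $E$, and compose with $\Theta$. We obtain $\Psi\colon A\to M_2(N_\infty)$, equal to $\psi\oplus\sigma$ modulo $M_2(J)$, with $[\Psi,\psi\oplus\sigma]=\lambda$. Proposition 6.3 gives a full lift $\phi$ of $\theta$ with $[\phi,\psi]=\lambda$. By Lemma 5.2, $\operatorname{Inv}(\phi)=\Phi^E$. ∎

**Proof of Theorem 1.** A non-zero trace cannot vanish on a full positive element. So full maps induce faithful morphisms. By (I3), the induced morphism depends only on the approximate unitary equivalence class.

*Uniqueness.* Let $\phi,\psi\colon A\to B$ be full and agree on $\underline KT_s$. Then $\iota\phi$ and $\iota\psi$ are full and agree on $\operatorname{Inv}$. By Proposition 7.1(1), they are conjugate in $N_\infty$. Lifting the conjugating unitary to a sequence of unitaries in $N\subseteq\mathcal M(B)$ gives approximate unitary equivalence.

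*Existence.* Let $\Phi$ be faithful, and take $\phi\colon A\to E$ from Proposition 7.1(2). We use the reparametrisation argument of [Ga1, Theorem 4.3].

A map $r\colon\mathbb N\to\mathbb N$ with $r(n)\to\infty$ induces an endomorphism $r^*(x_n)=(x_{r(n)})$ of $N_\infty$. It fixes $B$ pointwise, so it preserves $E$ and takes large elements to large elements. Thus $r^*\phi$ is full. Since $r^*\iota=\iota$, we also have $\operatorname{Inv}(r^*\phi)=\Phi^E$. By Proposition 7.1(1), all the maps $r^*\phi$ are mutually conjugate.

Represent $\phi$ by functions $\phi_n\colon A\to B$. For every finite $\mathcal F\subseteq A$ and $\varepsilon>0$, there is $m$ with the following property: for all $n,k\ge m$, some unitary in $N$ conjugates $\phi_n$ to within $\varepsilon$ of $\phi_k$ on $\mathcal F$. Otherwise, a sequence of failing pairs would give two reparametrisations that are not conjugate.

Apply this with increasing finite sets having dense union, and with tolerances $2^{-i}$. We obtain $r(1)<r(2)<\cdots$ and unitaries $u_i\in N$ such that $u_i\phi_{r(i)}(a)u_i^*$ is Cauchy for all $a$ in a dense subset of $A$. With $u=(u_i)$, it follows that
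$$\operatorname{Ad}(u)\circ r^*\phi=\iota\phi_0$$
for a ∗-homomorphism $\phi_0\colon A\to B$. Then $\underline KT_s(\phi_0)^E=\Phi^E$, so $\underline KT_s(\phi_0)=\Phi$.

Finally, let $a\ne0$, and let $L$ be the ideal of $B$ generated by $\phi_0(a)$. Since $\iota\phi_0$ is full, the ideal $L_\infty$ of $N_\infty$ contains $B$. Hence $L=B$, and $\phi_0$ is full. ∎

**Proof of Corollary 2.** A simple algebra has a one-point primitive ideal space, and the full maps into it are exactly the embeddings. ∎

**Proof of Corollary 3.** Injectivity is the uniqueness part of Theorem 1. Let $\Phi$ be an automorphism of $\underline KT_s(A)$. Both $\Phi$ and $\Phi^{-1}$ are faithful, because non-zero traces on a simple algebra are faithful. Realise them by embeddings $\phi$ and $\psi$.

By uniqueness, $\phi\psi$ and $\psi\phi$ are approximately inner. Two-sided intertwining for stable algebras [GM, Proposition 8.9] shows that $\phi$ is approximately unitarily equivalent to an automorphism. This automorphism induces $\Phi$. ∎

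**Proof of Corollary 4.** Apply Theorem 1 to $B\otimes\mathcal K$, and put $p=1_B\otimes e_{11}$. A faithful morphism preserving the class of the unit is induced by a full map $\phi$ with $[\phi(1)]=[p]$. By (Z2), applied in a matrix algebra over $B$, the projections $\phi(1)$ and $p$ are equivalent. By stability they are conjugate by a multiplier unitary. Conjugating $\phi$ gives the required unital map into $B$.

For uniqueness, the multiplier unitaries provided by Theorem 1 asymptotically commute with $p$. Their compressions are therefore asymptotically close to unitaries in $B$, and these implement the approximate unitary equivalence. ∎
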